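\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\Real}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\ham}{\mathbf H}
\newcommand{\R}{\mathbf R}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ric}{\operatorname{Rc}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\e}{\varepsilon}

\begin{document}

\title[The range of the Ehlers--Kundt conjecture]{Ricci-flat Hamiltonians and the exact range of the Ehlers--Kundt conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Ehlers--Kundt conjecture says that a geodesically complete Ricci-flat pp-wave is a plane wave. Flores and S\'anchez proved it in dimension four for profiles of polynomial growth. We show that polynomial growth is its exact range of validity in every dimension at least four. For any faster rate of growth, a generic time-independent harmonic potential on the plane is complete, and all of its trajectories are even bounded. We also prove that the conjecture holds without a growth condition for strongly causal spacetimes.
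\end{abstract}

\maketitle

\section{Introduction}

The pp-waves are among the simplest exact models of gravitational radiation, and their geodesics are governed by classical mechanics. In this paper, we study when they are complete.

A \emph{vacuum potential} is a smooth function $V:\Real\times\Real^n\to\Real$, $n\geq2$, such that $V(t,\cdot)$ is harmonic for each $t$. It defines a Ricci-flat Lorentzian manifold $M_V=(\Real^{n+2},g_V)$, called a vacuum pp-wave, where
\begin{equation}\label{metric}
g_V=2\,dt\,dv-2V(t,x)\,dt^2+|dx|^2.
\end{equation}
We call $V$ \emph{quadratic} if each $V(t,\cdot)$ is a polynomial of degree at most two. This is the case in which $M_V$ is a plane wave. We call $V$ \emph{complete} if every solution of
\begin{equation}\label{newton}
\ddot x=-\nabla V(t,x)
\end{equation}
is defined for all time. This is equivalent to the geodesic completeness of $M_V$. Quadratic potentials are complete. In 1962, Ehlers and Kundt \cite{EhKu} conjectured the converse for $n=2$.

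\begin{prob}\label{prob}
Is every complete vacuum potential quadratic?
\end{prob}

Flores and S\'anchez \cite{FlSa2} showed that the answer is yes if $n=2$ and $V$ is polynomially bounded in $x$, locally uniformly in $t$. Costa e Silva, Flores, and Herrera \cite{CoFlHe} proved it for time-independent potentials when $n=2$ and the spacetime is strongly causal. Leistner and Schliebner \cite{LeSc} proved the analogue for compact pp-waves. In the other direction, it fails for impulsive waves, whose potentials are distributions in $t$ \cite{FrGrSt}. We also have an unconfirmed recollection of a recent announcement of a smooth counterexample. For this reason, we claim no priority for the bare failure of the conjecture.

Our aim is to determine exactly where it fails. We prove that it holds for polynomial growth in every dimension, and that it fails for every faster growth rate, already for real analytic, time-independent potentials. The failure is generic. It is also stronger than completeness, since every trajectory of our potentials is bounded, although a non-constant harmonic function has no local minimum.

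The approach has a parallel in Lee's work on displacement interpolations \cite{Le}. There, Ricci curvature is replaced by the trace of the curvature of a Hamiltonian system in the sense of \cite{AgGa}. The Hamiltonian is then treated as an unknown, and its metric and potential carry functional parameters which are chosen last. In our setting the vacuum equation says that this trace vanishes. This equation leaves two parameters free: a flat conformal metric and a harmonic drift. We use each of them to confine trajectories.

Several ideas are borrowed. Widening the tracts of a harmonic function in order to control it along every path goes back to Barth, Brannan, and Hayman \cite{BaBrHa}. Our barrier is modeled on the mushroom billiards of \cite{Bu}, with the caustics supplied by Moser's twist theorem \cite{Mo}. Confinement by an oscillating harmonic field is the principle of the Kapitza pendulum and the Paul trap \cite{Pa}. The argument for polynomials is a form of Levine's concavity method \cite{Lev}. The relation between the action and the causal structure of $M_V$ is developed in \cite{FlSa1,Mi}.

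The results are stated in Section \ref{MR}. Section \ref{RFH} describes the Hamiltonians that we use, and Section \ref{AIB} constructs the barrier. Sections \ref{PM} to \ref{PC} contain the proofs of the theorems.

\section{Main Results}\label{MR}

A \emph{gauge} is a non-decreasing function $\varphi:[0,\infty)\to[1,\infty)$. It is \emph{superpolynomial} if
\[
\lim_{r\to\infty}\frac{\log\varphi(r)}{\log r}=\infty.
\]
For such a gauge, let $\mathcal A_\varphi$ be the closure of the real harmonic polynomials on $\Real^2$ in the norm
\[
\|V\|=\sup_x\frac{|V(x)|}{\varphi(|x|)}.
\]
This is a Banach space of time-independent vacuum potentials.

\begin{thm}\label{main}
Let $\varphi$ be a superpolynomial gauge. There is a dense $G_\delta$ subset of $\mathcal A_\varphi$ whose elements $V$ are not polynomials and have the following property: every solution of (\ref{newton}) is defined and bounded on $\Real$.
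\end{thm}

Each such $M_V$ is a real analytic, geodesically complete, Ricci-flat four-manifold which is not a plane wave. Every timelike geodesic of $M_V$ has bounded transverse coordinates.

Next, we extend the theorem of \cite{FlSa2} to all dimensions. No uniformity in $t$ is needed.

\begin{thm}\label{poly}
Let $V$ be a complete vacuum potential on $\Real\times\Real^n$. If $V(t,\cdot)$ is a polynomial for each $t$, then $V$ is quadratic.
\end{thm}

These two theorems answer Problem \ref{prob} in every growth class.

\begin{cor}\label{sharp}
Let $n\geq2$ and let $\varphi$ be a gauge. The following are equivalent.
\begin{enumerate}
\item Every complete vacuum potential on $\Real\times\Real^n$ for which $V(t,x)/\varphi(|x|)$ is bounded is quadratic.
\item The same holds for time-independent potentials.
\item The gauge $\varphi$ is not superpolynomial.
\end{enumerate}
\end{cor}

For $n>2$, the examples given by Theorem \ref{main} depend on two coordinates only. If time dependence is allowed, then completeness is generic in all dimensions. For a superpolynomial gauge $\varphi$, consider the vacuum potentials which are polynomials in $x\in\Real^n$ with smooth $2\pi$-periodic coefficients. Let $\mathcal V^n_\varphi$ be the Fr\'echet space obtained by closing them in the norms
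\[
\|V\|_m=\max_{l\leq m}\,\sup_{t,x}\frac{|\partial_t^lV(t,x)|}{\varphi(|x|)},\qquad m=0,1,2,\dots
\]
By the interior estimates for harmonic functions, convergence in these norms implies smooth convergence on compact sets. So the elements of $\mathcal V^n_\varphi$ are vacuum potentials.

\begin{thm}\label{drift}
For each $n\geq 2$, the complete non-quadratic potentials contain a dense $G_\delta$ subset of $\mathcal V^n_\varphi$.
\end{thm}

Finally, we consider the transportation cost associated with (\ref{newton}),
\begin{equation}\label{cost}
c_{t_0,t_1}(x_0,x_1)=\inf_\gamma\int_{t_0}^{t_1}\Big(\frac12|\dot\gamma|^2-V(t,\gamma)\Big)dt,
\end{equation}
where $\gamma$ runs over the smooth paths from $x_0$ to $x_1$. Its finiteness does single out the plane waves.

\begin{thm}\label{causal}
Let $V$ be a vacuum potential such that $V(t_0,\cdot)$ is not a polynomial of degree at most two. Then $c_{t_0,t_1}\equiv-\infty$ for all $t_1>t_0$, and every point of the hypersurface $\{t=t_0\}$ in $M_V$ has chronological future $\{t>t_0\}$.
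\end{thm}

In \cite{CoFlHe}, the authors proposed a rigidity statement for spacetimes with a parallel null vector field and proved it in the presence of an additional, transversal Killing field. The following result needs no such field.

\begin{cor}\label{brinkmann}
Let $M$ be a connected, geodesically complete, strongly causal, Ricci-flat Lorentzian manifold with a parallel null vector field $\xi$. Assume either that $\dim M=4$, or that $\dim M>4$ and $\Rm(X,Y)=0$ for all $X,Y\perp\xi$. Then $M$ is covered by a plane wave.
\end{cor}

\section{Ricci-flat Hamiltonians}\label{RFH}

We begin with the standard relation between (\ref{metric}) and (\ref{newton}). Along a geodesic of $g_V$, the derivative $t'$ is a constant $a$, and
\[
x''=-a^2\nabla V,\qquad (v'-2aV)'=-a^2\partial_tV.
\]
The last equation is solved by integration. Hence $M_V$ is geodesically complete if and only if $V$ is complete.

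The non-zero components of the curvature tensor $\Rm$ are the entries of $\nabla^2V$, and $\ric=\Delta V\,dt^2$. Where $\nabla^2V\neq0$, the only null direction in the kernel of $\Rm$ is that of $\partial_v$. The covariant derivatives of $\Rm$ in directions orthogonal to $\partial_v$ are the third derivatives of $V$ in $x$. So $M_V$ is not isometric to a plane wave unless $V$ is quadratic.

Let $g$ be a Riemannian metric, let $U$ and $W$ be time-dependent functions, and let
\[
\ham=\frac12|p|_g^2+p(\nabla W)+U.
\]
By \cite[Proposition 5.1 and Theorem 10.1]{Le}, the curvature $\R$ of this Hamiltonian satisfies
\begin{equation}\label{trace}
\tr\R=\ric_g(p+\nabla W,p+\nabla W)+\Delta_g\Big(U-\partial_tW-\frac12|\nabla W|^2\Big).
\end{equation}
For (\ref{newton}) this is $\Delta V$. By (\ref{trace}), the following two families have $\tr\R=0$. In both cases the reduction to (\ref{newton}) is a direct change of variables.

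The first family lives on the unit disc $\D\subset\C$ and is given by
\begin{equation}\label{fam1}
\ham=\frac{|p|^2}{2|\psi'(\zeta)|^2}+U(\zeta),
\end{equation}
where $U$ is harmonic and $\psi$ is an arbitrary univalent function. The map $\psi$ carries it to (\ref{newton}) with $V=U\circ\psi^{-1}$.

The second family lives on $\Real^n$ and is given by
\begin{equation}\label{fam2}
\ham=\frac12|p|^2+p\cdot\nabla W+\frac12|\nabla W|^2+V_0,
\end{equation}
where $V_0$ and $W$ are vacuum potentials. The substitution $p=\dot x-\nabla W$ carries it to (\ref{newton}) with $V=V_0-\partial_tW$.

We will work with (\ref{fam1}) one energy level at a time. For a smooth real function $m$ on a plane domain, an \emph{$m$-orbit} is a solution of
\[
\ddot z=\nabla m(z),\qquad |\dot z|^2=2m(z).
\]
If $V$ is time-independent, the solutions of (\ref{newton}) with energy $e$ are the $(e-V)$-orbits. The following is the Maupertuis principle.

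\begin{lem}\label{conf}
Let $\Psi$ be a conformal diffeomorphism and let $c>0$. Up to an increasing change of parameter, $\Psi$ identifies the orbits of $c\,(m\circ\Psi)|\Psi'|^2$ with the $m$-orbits.
\end{lem}

\begin{proof}
The constant $c$ only rescales time. For $c=1$, the Hamiltonian $\frac12|p|^2-(m\circ\Psi)|\Psi'|^2$ is $|\Psi'|^2$ times the pullback of $\frac12|p|^2-m$. So the two Hamiltonian vector fields are positively proportional on their common zero level.
\end{proof}

\section{An Invariant Barrier}\label{AIB}

In this section, we construct a model with a stable periodic orbit which stops on the zero velocity curve. Write $z=x+iy$ and set
\[
\mathcal B=\{|x|\leq3,\ |y|\leq2\},\qquad z_0=-\frac{i\pi}2,
\]
\[
h=\re\cos z=\cos x\cosh y,\qquad m_\e=e^{\e h}\cos y.
\]
We use the small twist theorem in the following form.

\begin{thm}\label{moser}\cite{Mo}
There is an integer $\ell$ and, for each interval $[r_1,r_2]$ with $r_1<r_2$, a number $\delta>0$ with the following property. Let $0<\gamma\leq1$, and consider a smooth embedding of $(\Real/2\pi\mathbb Z)\times[r_1,r_2]$ of the form
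\[
(\theta,r)\mapsto\big(\theta+\gamma(r+f_1(\theta,r)),\ r+\gamma f_2(\theta,r)\big),\qquad \|f_1\|_{C^\ell}+\|f_2\|_{C^\ell}<\delta.
\]
If every closed curve $r=\rho(\theta)$ meets its image, then some such curve is invariant.
\end{thm}

\begin{prop}\label{barrier}
For each sufficiently small $\e>0$, there are a closed disc $N$ centered at $z_0$ in the interior of $\mathcal B$ and an open neighborhood $\mathcal N$ of $m_\e$ in $C^\infty(\mathcal B)$ such that, for $m\in\mathcal N$, no $m$-orbit starting in $N$ reaches $\partial\mathcal B$.
\end{prop}

\begin{proof}
Let $\gamma=\sqrt\e$ and $\eta=\dot x/\gamma$. The $m_\e$-orbits satisfy
\[
\dot x=\gamma\eta,\qquad \dot\eta=-\gamma\,e^{\gamma^2h}\sin x\cosh y\cos y,\qquad \ddot y=\partial_y\big(e^{\gamma^2h}\cos y\big).
\]
We use $(x,\eta)$ as coordinates on the section $\{y=0,\ \dot y>0\}$, where $\dot y=(2e^{\gamma^2h}-\gamma^2\eta^2)^{1/2}$. These equations and initial values are smooth in $\gamma$ at $\gamma=0$. For $\gamma=0$, the variables $x$ and $\eta$ are constant, and $y$ is the solution $y_0$ of $\ddot y=-\sin y$ with amplitude $\pi/2$. Let $T$ be its period and let
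\[
\kappa=\int_0^T\cosh y_0\cos y_0\,dt>0,\qquad \mathcal P(x,\eta)=\frac T2\eta^2+\kappa(1-\cos x).
\]
Let $D$ be the disc $\{\mathcal P\leq3\kappa/2,\ |x|<\pi\}$, on which $|x|\leq 2\pi/3$. For small $\gamma$, the return map is defined on $D$, and the orbits stay in the interior of $\mathcal B$ until they return. The return map is
\[
(x,\eta)\mapsto(x,\eta)+\gamma(T\eta,-\kappa\sin x)+O(\gamma^2)
\]
in $C^\ell(D)$. So it differs by $O(\gamma^2)$ from the time $\gamma$ map of the pendulum Hamiltonian $\mathcal P$.

The period of a pendulum has positive derivative with respect to its energy. We may therefore use the angle variable $\theta$ and the frequency $r$ of $\mathcal P$ as coordinates near the annulus $A=\{\kappa/4\leq\mathcal P\leq\kappa\}\subset D$. In these coordinates the return map has the form in Theorem \ref{moser}, with $\|f_1\|_{C^\ell}+\|f_2\|_{C^\ell}=O(\gamma)$. Fix $\gamma$ so small that this sum is less than $\delta/2$.

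Now let $m$ be close to $m_\e$. The return map of the $m$-orbits is still defined on $D$, its orbits stay in the interior of $\mathcal B$ until they return, and the above sum is less than $\delta$. This map is an embedding of $D$ which is close to the identity. As a Hamiltonian return map, it preserves $dx\wedge d\eta$. Hence a curve $r=\rho(\theta)$ and its image both surround the origin and enclose the same area, so they meet.

By Theorem \ref{moser}, there is an invariant curve in $A$. The disc which it bounds is invariant and contains $D_0=\{\mathcal P<\kappa/4\}\cap D$. Therefore, an $m$-orbit which crosses the section in $D_0$ never reaches $\partial\mathcal B$ afterwards.

The $m_\e$-orbit starting at $z_0$ starts from rest and moves up the line $x=0$. It crosses the section transversally at $(x,\eta)=(0,0)$. If $N$ and $\mathcal N$ are small, then an $m$-orbit starting in $N$ has small initial speed, because $m_\e(z_0)=0$. So it follows this orbit and crosses the section in $D_0$.
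\end{proof}

We now fix $\e$ as in Proposition \ref{barrier} and so small that $\e|\cos z|<\pi$ on the strip $\Sigma=\{|y|<\pi/2\}$. Let $G$ be an entire function with
\begin{equation}\label{G}
G'(z)=\exp\Big(-\frac z2+\frac\e2\cos z\Big),\qquad\text{so that}\qquad m_\e=e^x\cos y\,|G'|^2.
\end{equation}

\begin{lem}\label{univ}
The function $G$ is univalent on $\Sigma$.
\end{lem}

\begin{proof}
The map $s=e^{-z/2}$ takes $\Sigma$ conformally onto a convex sector. There $dG/ds=-2\exp(\frac\e2\cos z)$ has negative real part. Integration along segments shows that $G$ is injective.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{PM}

Fix an integer $d\geq1$, let $\zeta_1,\dots,\zeta_d$ be the $d$-th roots of unity, and set
\[
u(\zeta)=\re\frac{1+\zeta^d}{1-\zeta^d},\qquad Z=\{\zeta\in\D: u(\zeta)\geq1/4\}.
\]
The function $u$ is positive and harmonic on $\D$. It tends to zero at every boundary point other than the $\zeta_i$. We take $U=1-u$ in (\ref{fam1}). A trajectory with energy near zero can then escape only towards one of the points $\zeta_i$, and we will choose $\psi$ so that it meets the barrier on each of these routes.

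Let $\mathcal U$ be the set of univalent functions on $\D$, with the topology of locally uniform convergence. We say that $\psi\in\mathcal U$ has a \emph{half-plane end} at $\zeta_*\in\partial\D$ if there is a half-plane $\Pi=\{\im w>-M\}$ such that:
\begin{itemize}
\item $\psi(\D)$ is contained in $\Pi$ and contains all points of $\Pi$ of large modulus;
\item the extension of $\psi^{-1}$ to a neighborhood of $\infty$ by Schwarz reflection sends $\infty$ to $\zeta_*$.
\end{itemize}
This extension is conformal at $\infty$. In particular, $\psi(\zeta)\to\infty$ as $\zeta\to\zeta_*$.

The next lemma is a variant of the classical density of slit mappings \cite[Chapter 3]{Du}.

\begin{lem}\label{ends}
For each $\zeta_*\in\partial\D$, the functions with a half-plane end at $\zeta_*$ are dense in $\mathcal U$.
\end{lem}

\begin{proof}
Let $\psi_0\in\mathcal U$. Replacing it by $\psi_0(r\zeta)$ with $r$ close to $1$, we may assume that it is univalent near $\overline\D$. Choose $\Pi$ containing $\psi_0(\overline\D)$. Choose a simple arc $\Gamma$ from $\partial\Pi$ to $\psi_0(\zeta_*)$ whose interior lies in $\Pi\setminus\psi_0(\overline\D)$. Let $I_k\subset\partial\D$ be decreasing open arcs of length $1/k$ which have $\zeta_*$ as an endpoint. The domains
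\[
\Omega_k=\Pi\setminus\big(\Gamma\cup\psi_0(\partial\D\setminus I_k)\big)
\]
are simply connected. They converge to the kernel $\psi_0(\D)$ with respect to $\psi_0(0)$. Let $\psi_k:\D\to\Omega_k$ be the Riemann maps with $\psi_k(0)=\psi_0(0)$ and $\psi_k'(0)/\psi_0'(0)>0$. By Carath\'eodory's kernel theorem, $\psi_k\to\psi_0$. Each $\psi_k$ has a half-plane end at some point $\eta_k$.

We claim that $\eta_k\to\zeta_*$. Otherwise, a subsequence converges to a point $\eta\neq\zeta_*$. The univalent maps $\chi_k=\psi_k^{-1}\circ\psi_0:\D\to\D$ converge to the identity, so they are uniformly bounded away from zero near $\partial\D$. For large $k$, the modulus $|\chi_k|$ tends to $1$ on a fixed arc around $\eta$. By reflection and Vitali's theorem, the $\chi_k$ extend to a fixed disc around $\eta$ and converge there to the identity. By Hurwitz's theorem, $\eta_k=\chi_k(\eta_k')$ for some $\eta_k'$ in this disc, and $|\eta_k'|=1$ by the reflection formula. As $s\uparrow1$, we have $\chi_k(s\eta_k')\to\eta_k$, while $\psi_k(\chi_k(s\eta_k'))=\psi_0(s\eta_k')$ stays bounded. This contradicts the fact that $\psi_k$ tends to infinity at $\eta_k$.

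Hence the functions $\psi_k(\eta_k\zeta/\zeta_*)$ converge to $\psi_0$, and they have a half-plane end at $\zeta_*$.
\end{proof}

Let $\mathcal O_i$ be the set of $\psi\in\mathcal U$ for which there are $\delta_i\in(0,1/2)$ and an open set $\mathcal N_i\subset C^\infty(\D)$ with the following two properties. Here $C^\infty(\D)$ has the topology of smooth convergence on compact sets.
\begin{itemize}
\item The function $(u-b)|\psi'|^2$ belongs to $\mathcal N_i$ for every $b\in[1/2,3/2]$.
\item If $m\in\mathcal N_i$, then no segment of an $m$-orbit contained in $Z$ starts in $\{|\zeta|\leq1/2\}$ and reaches $\{|\zeta-\zeta_i|\leq\delta_i\}$.
\end{itemize}
The set $\mathcal O_i$ is invariant under $\psi\mapsto\alpha\psi+\beta$ for $\alpha\neq0$.

\begin{lem}\label{dense}
Each $\mathcal O_i$ is open and dense in $\mathcal U$.
\end{lem}

\begin{proof}
It is open because $[1/2,3/2]$ is compact. By Lemma \ref{ends}, it remains to approximate a function $\psi$ with a half-plane end at $\zeta_i$. After a translation, $\Pi$ is the upper half-plane.

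Near $w=\infty$, the function $u\circ\psi^{-1}$ is the real part of a holomorphic function with a simple pole at $\infty$. It vanishes on the real axis and is positive above it. Therefore,
\begin{equation}\label{expand}
u(\psi^{-1}(w))=c\,\im w+k(w)\qquad\text{for }|w|>M_1,
\end{equation}
where $c>0$ and $k$ is bounded and harmonic on all of $\{|w|>M_1\}$.

For $\Lambda>0$, the map $w=\Lambda(ie^z-1)$ takes $\Sigma$ conformally onto $\Pi$, and $z_0$ is its only zero in $\mathcal B$. So
\[
z=z_\Lambda(\zeta):=z_0+\log\Big(1+\frac{\psi(\zeta)}\Lambda\Big)
\]
is a conformal coordinate on $\D$ with values in $\Sigma$. Define
\[
\psi_\Lambda=\Lambda\,\frac{G\circ z_\Lambda-G(z_0)}{G'(z_0)}.
\]
By Lemma \ref{univ}, $\psi_\Lambda\in\mathcal U$. Moreover, $\psi_\Lambda\to\psi$ as $\Lambda\to\infty$. We show that $\psi_\Lambda\in\mathcal O_i$ for large $\Lambda$.

By Lemma \ref{conf}, the orbits of $(u-b)|\psi_\Lambda'|^2$ become, in the coordinate $z$, the orbits of
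\[
m_{\Lambda,b}=\frac{u-b}{c\Lambda}\,|G'(z)|^2.
\]
Since $\im w=\Lambda e^x\cos y$, equations (\ref{G}) and (\ref{expand}) give
\[
m_{\Lambda,b}=m_\e+\frac{k(w)-b}{c\Lambda}\,|G'(z)|^2\qquad\text{for }|w|>M_1.
\]
We use this formula to extend $m_{\Lambda,b}$ across $\partial\Sigma$. The function $k(w)$ is harmonic in $z$ and bounded independently of $\Lambda$. Hence $m_{\Lambda,b}\to m_\e$ smoothly on compact subsets of $\mathcal B\setminus\{z_0\}$, uniformly for $b\in[1/2,3/2]$.

Let $N$ and $\mathcal N$ be given by Proposition \ref{barrier}, and let $\mathcal B'$ be the closure of $\mathcal B\setminus N$. Fix a smooth function $\beta_1$ which equals $0$ near $z_0$ and $1$ near $\mathcal B'$. Fix $\Lambda$ so large that $z_\Lambda(\{|\zeta|\leq1/2\})\subset N$, that $|w|>M_1$ on the support of $\beta_1$ in $\mathcal B$, and that
\[
\widetilde m_b:=m_\e+\beta_1(m_{\Lambda,b}-m_\e)\in\mathcal N\qquad\text{for all }b\in[1/2,3/2].
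\]
We may assume that $\psi(\D)$ contains $\Pi\cap\{|w|>M_1\}$. Since (\ref{expand}) vanishes for real $w$, the set $z_\Lambda(Z)\cap\mathcal B'$ is a compact subset of $z_\Lambda(\D)$. Let $\beta_2\in C_c^\infty(z_\Lambda(\D))$ equal $1$ near this set. Since $\psi$ tends to infinity at $\zeta_i$, we can also choose $\delta_i$ so that $z_\Lambda(\zeta)\notin\mathcal B$ when $|\zeta-\zeta_i|\leq\delta_i$.

Let $m=(u-b)|\psi_\Lambda'|^2+\mu$. In the coordinate $z$, its orbits are those of $m_{\Lambda,b}+\widehat\mu$, where $\widehat\mu$ depends linearly and continuously on $\mu\in C^\infty(\D)$. If $\mu$ lies in a small open neighborhood of zero, then $\widetilde m_b+\beta_2\widehat\mu\in\mathcal N$ for all $b\in[1/2,3/2]$. Let $\mathcal N_i$ be the set of the corresponding functions $m$.

Suppose that, for such an $m$, an orbit segment in $Z$ joins $\{|\zeta|\leq1/2\}$ to $\{|\zeta-\zeta_i|\leq\delta_i\}$. In the coordinate $z$, it contains a segment in $z_\Lambda(Z)\cap\mathcal B'$ which runs from $\partial N$ to $\partial\mathcal B$. This segment is also an orbit of $\widetilde m_b+\beta_2\widehat\mu$, which contradicts Proposition \ref{barrier}.
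\end{proof}

We now return to the plane.

\begin{prop}\label{model}
Let $d\geq1$ and $a\in\C\setminus\{0\}$. There are a polynomial $F(z)=az^d+O(z^{d+1})$, a number $\rho>0$, and a neighborhood of $\re F$ among the harmonic functions on $\C$, in the topology of locally uniform convergence, with the following property. For each $V$ in this neighborhood, every solution of (\ref{newton}) with $|x(0)|,|\dot x(0)|\leq\rho$ is defined and bounded on $[0,\infty)$.
\end{prop}

\begin{proof}
By Lemma \ref{dense}, there is a function $\psi\in\mathcal O_1\cap\dots\cap\mathcal O_d$. We normalize it so that $\psi(0)=0$ and $\psi'(0)^d=-2/a$. Define $F_0$ on $\psi(\D)$ by
\[
F_0(\psi(\zeta))=-\frac{2\zeta^d}{1-\zeta^d}.
\]
Then $F_0(z)=az^d+O(z^{d+1})$ at the origin, and $\re F_0\circ\psi=1-u$. The set
\[
K=\{\zeta\in Z:|\zeta-\zeta_i|\geq\delta_i\text{ for all }i\}
\]
is a compact neighborhood of $0$ in $\D$. Among the harmonic functions on $\psi(\D)$, there is an open neighborhood $\mathcal W$ of $\re F_0$ such that each $V\in\mathcal W$ satisfies $|V-\re F_0|<1/8$ on $\psi(K)$ and
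\[
(e-V\circ\psi)|\psi'|^2\in\mathcal N_1\cap\dots\cap\mathcal N_d\qquad\text{for }|e|\leq1/2.
\]

If $\rho$ is small, independently of $V\in\mathcal W$, then a solution with $|x(0)|,|\dot x(0)|\leq\rho$ starts in $\psi(K\cap\{|\zeta|\leq1/2\})$ and has energy $e\in[-1/2,1/2]$. While it stays in $\psi(K)$, the inequality $V\leq e$ gives $u\geq3/8>1/4$. So it can leave $\psi(K)$ only by reaching $|\zeta-\zeta_i|=\delta_i$ for some $i$. This is excluded by Lemma \ref{conf} and the definition of $\mathcal O_i$. The solution therefore stays in $\psi(K)$ with bounded speed, and it exists for all positive time.

The domain $\psi(\D)$ is simply connected. Runge's theorem, applied to $(F_0-az^d)/z^{d+1}$, gives a polynomial $F=az^d+O(z^{d+1})$ with $\re F\in\mathcal W$. The harmonic functions on $\C$ whose restrictions lie in $\mathcal W$ form the required neighborhood.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
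For $j\geq1$, consider the set of $V\in\mathcal A_\varphi$ for which all solutions with $|x(0)|,|\dot x(0)|\leq j$ are defined and bounded on $[0,\infty)$. Let $\mathcal G_j$ be its interior. We claim that $\mathcal G_j$ is dense.

It is enough to approximate $\re f$, where $f$ is a non-constant polynomial with leading term $az^d$. Let $F=az^d+\sum_{k>d}b_kz^k$ be given by Proposition \ref{model}, and set
\[
f_R(z)=f(z)+\sum_{k>d}b_kR^{d-k}z^k.
\]
The sum is finite and $\varphi$ is superpolynomial. So $\re f_R\to\re f$ in $\mathcal A_\varphi$ as $R\to\infty$. At the same time, $R^{-d}f_R(Rz)\to F(z)$ locally uniformly.

The substitution $x(t)=R\,\xi(R^{d/2-1}t)$ transforms (\ref{newton}) for $V$ into (\ref{newton}) for $R^{-d}V(R\,\cdot)$. It transforms the above initial data into data with $|\xi(0)|\leq j/R$ and $|\dot\xi(0)|\leq jR^{-d/2}$. Hence, for each large $R$, Proposition \ref{model} applies to all $V$ in a neighborhood of $\re f_R$. Thus $\re f_R\in\mathcal G_j$, and the claim follows.

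The polynomials of degree at most $j$ form a closed, nowhere dense subspace. We remove this subspace from $\mathcal G_j$ and intersect over $j$. By Baire's theorem, the result is a dense $G_\delta$ set. Boundedness for negative time follows by reversing the initial velocity.
\end{proof}

\section{Proof of Theorem \ref{drift}}

In this section, we use the family (\ref{fam2}). If $W$ oscillates quickly in time, then $p\cdot\nabla W$ averages to zero, while $\frac12|\nabla W|^2$ acts as a confining potential.

\begin{proof}[Proof of Theorem \ref{drift}]
Let $\mathcal C_j$ be the set of $V\in\mathcal V^n_\varphi$ such that every solution with $|t_0|,|x(t_0)|,|\dot x(t_0)|\leq j$ is defined on $[-j,j]$. These initial data form a compact set, so $\mathcal C_j$ is open by continuous dependence. The intersection of the $\mathcal C_j$ is the set of complete potentials. The quadratic potentials form a closed proper subspace. So it is enough to show that each $\mathcal C_j$ is dense.

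Let $V_0\in\mathcal V^n_\varphi$ be a polynomial in $x$ of degree at most $d$, where $d\geq1$, and fix $m$. Choose an integer $L>3d+4+m(2d+2)$ and set
\[
w(\theta,y)=\sum_{k=2}^n\re\big(e^{ik\theta}(y_1+iy_k)^L\big).
\]
This function is harmonic in $y$ and has mean zero in $\theta$. The mean of $\frac12|\nabla w|^2$ in $\theta$ is
\[
U(y)=\frac{L^2}2\sum_{k=2}^n(y_1^2+y_k^2)^{L-1},
\]
which is a proper function. For a large integer $R$, let $\omega=R^{2d+2}$ and
\[
W(t,x)=R^{d+2}w(\omega t,x/R),
\]
\[
V_R=V_0-\partial_tW=V_0-R^{3d+4-L}(\partial_\theta w)(\omega t,x).
\]
Then $V_R\in\mathcal V^n_\varphi$. By the choice of $L$, we have $\|V_R-V_0\|_m\to0$ as $R\to\infty$.

In the variables $y=x/R$ and $q=R^{-d-1}(\dot x-\nabla W)$, equation (\ref{newton}) for $V_R$ reads
\[
\dot y=R^d(q+\nabla w),\qquad \dot q=-R^d\,\nabla^2w\,(q+\nabla w)-R^{-d-1}\nabla V_0(t,Ry).
\]
Let $E=\frac12|q|^2+U(y)$. On the compact set $\{E\leq1\}$, the derivatives $\dot y$ and $\dot q$ are $O(R^d)$, and
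\[
\dot E=R^dQ(\omega t,y,q)+O(R^{-2}),
\]
where
\[
Q=-\nabla^2w(q,q)+\nabla U\cdot\nabla w+q\cdot\nabla\Big(U-\frac12|\nabla w|^2\Big).
\]
Each term of $Q$ has mean zero in $\theta$. So $Q=\partial_\theta P$ for a smooth periodic function $P$ which does not depend on $R$. As long as $E\leq1$, we obtain
\[
\frac d{dt}\Big(E-\frac{R^d}\omega P(\omega t,y,q)\Big)=O(R^{-2})+O(R^{2d}/\omega)=O(R^{-2}).
\]
The initial data in the definition of $\mathcal C_j$ have $E=O(R^{-2})$. Hence, for large $R$, the function $E$ cannot reach $1$ on $[-j,j]$. Therefore $V_R\in\mathcal C_j$.
\end{proof}

\section{Proof of Theorem \ref{poly} and Corollary \ref{sharp}}

\begin{proof}[Proof of Theorem \ref{poly}]
Suppose that $V$ is not quadratic. The set of $t$ for which $\nabla^3V(t,\cdot)\not\equiv0$ is open and non-empty. By Baire's theorem, it contains an open interval on which the degree of $V(t,\cdot)$ is bounded. Let $d\geq3$ be the largest degree on this interval, attained at $t_0$, and let $I=[t_0,t_0+\tau]$ be a subinterval. For $t\in I$ and $r=|x|\geq1$, we have
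\begin{equation}\label{euler}
|x\cdot\nabla V-d\,V|\leq Cr^{d-1},\qquad|\partial_tV|\leq Cr^d.
\end{equation}

The leading part of $V(t_0,\cdot)$ is a non-zero homogeneous harmonic polynomial, so it has mean zero on the unit sphere. Hence it takes a value $-8a^2$, with $a>0$, at some unit vector $\nu$. For large $\rho$, consider the solution with
\[
x(t_0)=\rho\nu,\qquad\dot x(t_0)=(-2V(t_0,\rho\nu))^{1/2}\nu.
\]
Let $E=\frac12|\dot x|^2+V$ and $\sigma=r^{-d/2}\dot r$. Then $E(t_0)=0$ and $\sigma(t_0)\geq3a$. The constants below do not depend on $\rho$.

Suppose that the solution exists and satisfies $\sigma\geq a$ on $[t_0,t_1]\subset I$. On this interval $r$ is increasing and $dt\leq a^{-1}r^{-d/2}dr$. Since $\dot E=\partial_tV$ and $d\geq3$, it follows that
\[
|E|\leq Cr^{d/2+1}\leq Cr^{d-1/2}.
\]
By (\ref{euler}),
\[
r\ddot r+\dot r^2=|\dot x|^2-x\cdot\nabla V\geq\Big(1+\frac d2\Big)|\dot x|^2-d\,E-Cr^{d-1}.
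\]
Since $|\dot x|\geq\dot r$, this gives
\[
\dot\sigma=r^{-d/2-1}\Big(r\ddot r-\frac d2\dot r^2\Big)\geq-Cr^{(d-3)/2}.
\]
Therefore, if $\rho$ is large,
\[
\sigma\geq3a-C\int_\rho^\infty r^{-3/2}dr\geq2a\qquad\text{on }[t_0,t_1].
\]
By continuity, $\dot r\geq ar^{d/2}$ holds as long as the solution exists in $I$. For large $\rho$, we have $\int_\rho^\infty a^{-1}r^{-d/2}dr<\tau$. So the solution does not exist on all of $I$, and $V$ is not complete.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sharp}]
Clearly (1) implies (2). If $\varphi$ is superpolynomial, then a potential from Theorem \ref{main}, regarded as a function of $(x_1,x_2)$ on $\Real^n$, violates (2). So (2) implies (3).

Assume (3). There are an integer $l$ and radii $r_k\to\infty$ with $\varphi(r_k)\leq r_k^l$. If $V/\varphi$ is bounded, then the Cauchy estimates on the balls of radius $r_k$ show that each $V(t,\cdot)$ is a polynomial. So (1) follows from Theorem \ref{poly}.
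\end{proof}

\section{Proof of Theorem \ref{causal} and Corollary \ref{brinkmann}}\label{PC}

\begin{proof}[Proof of Theorem \ref{causal}]
Let $A(\gamma)$ be the integral in (\ref{cost}). Suppose that it is bounded below on the paths from $x_0$ to $x_1$. Fix such a path $\gamma$ and a function $\beta\in C_c^\infty((t_0,t_1))$. The function
\[
k(y)=\int_{t_0}^{t_1}V(t,\gamma(t)+\beta(t)y)\,dt
\]
is harmonic on $\Real^n$. The lower bound for $A(\gamma+\beta y)$ gives $k(y)\leq C(1+|y|^2)$. By the one-sided Liouville theorem, $k$ is a polynomial of degree at most two. Hence
\[
0=\nabla^3k(0)=\int_{t_0}^{t_1}\beta(t)^3\,\nabla^3V(t,\gamma(t))\,dt.
\]
Since $\beta$ and $\gamma$ are arbitrary, $\nabla^3V$ vanishes on $(t_0,t_1)\times\Real^n$. By continuity it vanishes at $t=t_0$, which is a contradiction. Thus $c_{t_0,t_1}\equiv-\infty$.

We orient $M_V$ so that $t$ increases along future timelike curves. Let $(t_0,v_0,x_0)$ and $(t_1,v_1,x_1)$ be points with $t_1>t_0$. Choose $\gamma$ with $A(\gamma)<v_0-v_1$. Define $v(t)$ by $v(t_0)=v_0$ and
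\[
\dot v=-\frac12|\dot\gamma|^2+V(t,\gamma)-\lambda,\qquad\lambda=\frac{v_0-v_1-A(\gamma)}{t_1-t_0}>0.
\]
The curve $(t,v(t),\gamma(t))$ joins the two points, and its tangent vector has squared length $-2\lambda$. So it is timelike.
\end{proof}

For the corollary, we use the normal Brinkmann coordinates of \cite{GlLe}. We include their construction, since we need it globally.

\begin{proof}[Proof of Corollary \ref{brinkmann}]
Let $\dim M=n+2$. At a point of $M$, choose a null vector $T$ with $g(T,\xi)=1$ and orthonormal vectors $E_1,\dots,E_n$ orthogonal to $\xi$ and $T$. The vector $\xi$ lies in the kernel of $\Rm$. If $n=2$, then $\ric(E_1,\cdot)=\ric(E_2,\cdot)=0$ says that the two-form $\Rm(E_1,E_2,\cdot,\cdot)$ is also annihilated by $E_1$ and $E_2$. So this form vanishes. In all cases, therefore, $\Rm(X,Y)=0$ for $X,Y\perp\xi$.

Let $\gamma$ be the geodesic with $\gamma'(0)=T$, and extend the $E_i$ by parallel transport along $\gamma$. By completeness, we can define
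\[
\Phi:\Real^{n+2}\to M,\qquad\Phi(t,v,x)=\exp_{\gamma(t)}\Big(v\xi+\sum_ix_iE_i(t)\Big).
\]
The geodesic $\alpha(s)=\Phi(t,sv,sx)$ is orthogonal to $\xi$. So $\Rm(Y,\alpha')\alpha'=0$ for all $Y\perp\xi$. It follows that $d\Phi(\partial_v)=\xi$ and that $d\Phi(\partial_{x_i})$ is the parallel translate of $E_i(t)$ along $\alpha$.

Moreover, $d\Phi(\partial_t)=J(1)$, where $J$ is the Jacobi field along $\alpha$ with $J(0)=\gamma'(t)$ and $J'(0)=0$. If $Y\perp\xi$ is parallel along $\alpha$, then $g(J,Y)''=0$ by the symmetry of the Jacobi operator. Hence $g(J,\xi)=1$ and $g(J,E_i)=0$.

Therefore, $\Phi^*g$ has the form (\ref{metric}) for some function $V$. It is non-degenerate, so $\Phi$ is a local isometry. The function $V$ does not depend on $v$ because $\xi$ is a Killing field. It is harmonic in $x$ because $M$ is Ricci-flat.

Strong causality passes from $M$ to $M_V$. Indeed, suppose that $\Phi$ maps an open set $O'$ diffeomorphically onto $O$. If $O_1$ is a causally convex open set with compact closure in $O$, then its preimage in $O'$ is causally convex. In particular, distinct points of $M_V$ have distinct chronological futures. By Theorem \ref{causal}, $V$ is quadratic.

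So $M_V$ is a complete plane wave. A local isometry from a geodesically complete semi-Riemannian manifold to a connected one is a covering map \cite[Corollary 7.29]{ON}. Hence $\Phi$ is a covering map.
\end{proof}

\end{document}
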